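\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{remark}{section}

\def\R{\mathbb{R}}
\def\X{\mathcal{X}}
\def\E{\mathcal{E}}
\def\inte{\operatorname{int}}

\begin{document}

\title[Tutte embeddings without uniform convexity]{Random walks on Tutte embeddings without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that random walks and discrete harmonic functions on Tutte embeddings converge whenever the Maxwell--Cremona potentials converge to a strictly convex function. The limiting linearized Monge--Amp\`ere operator need not be uniformly elliptic, and the walks converge together with their time parametrization. The proof rests on an ABP estimate that is accurate to second order. It also gives an invariance principle for convex tessellations in every dimension.

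\bigskip

\noindent\textbf{Keywords:} Tutte embedding, linearized Monge--Amp\`ere equation, ABP estimate, invariance principle.

\bigskip

\noindent\textbf{AMS Subject Classifications MSC 2020:} 60F17, 60J27, 35J96, 35J70, 52A39.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let a particle move on a plane graph with straight edges, jumping from a vertex $v$ to a neighbour $w$ at a rate proportional to a conductance $c_{vw}=c_{wv}>0$. The drawing is a \emph{Tutte embedding} \cite{T63} when the particle has no drift, that is, when
$$
\sum_w c_{vw}(w-v)=0
$$
at every inner vertex. By the Maxwell--Cremona correspondence, such a medium is described by one convex function $\phi$, its \emph{potential}. This function is affine on the faces, and its gradient jumps by $c_{vw}|v-w|$ across the edge $vw$. Every convex piecewise affine function arises in this way. We remove vertices of degree two by the series law and take as generator
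\begin{equation}\label{1.1}
Lu(v)=\frac1{|\partial\phi(v)|}\sum_w c_{vw}\big(u(w)-u(v)\big),
\end{equation}
where $|\partial\phi(v)|$ is the area of the subdifferential.

Our subject is the scaling limit of these walks when the potentials $\phi_n$ converge to a function $\phi$. The expected generator is the linearized Monge--Amp\`ere operator
\begin{equation}\label{1.2}
\mathcal Lu=\operatorname{tr}\big((D^2\phi)^{-1}D^2u\big).
\end{equation}
For orthodiagonal maps $\phi$ is quadratic. There, convergence of harmonic functions was proved by Gurel-Gurevich, Jerison and Nachmias \cite{GJN20}, after \cite{CS11,S13}. Bou-Rabee and Gwynne \cite{BG24} treated the analogous tilings in higher dimensions, under a mild condition on the tiles. For general Tutte embeddings, the best result we know is due to Basok, Chelkak, Laslier and Russkikh \cite{BCLR25}. They prove that solutions of Dirichlet problems and Green's functions converge if
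\begin{equation}\label{1.3}
\lambda I\le D^2\phi\le\lambda^{-1}I
\end{equation}
for some $\lambda>0$. They expect the walks to converge as well, with their time parametrization, but leave that question open. Their proof uses the regularity theory of \cite{CLR23}, and they show that the crossing and volume estimates behind it are equivalent to a discrete form of \eqref{1.3}. This condition fails for $\phi(x)=|x|^4$ and for every potential with a crease or a conical point. It can also fail when $\det D^2\phi$ lies between positive constants \cite{W95}.

We prove that \emph{strict convexity of $\phi$ is enough} (Theorem \ref{t6.2}). In every strictly convex subdomain, the stopped walks converge in law from every starting point, and the solutions of the discrete Dirichlet problems converge uniformly. The walks converge both with the clock \eqref{1.1} and with that of \cite{BCLR25}, and the limits depend on the embeddings only through $\phi$. Nothing is assumed about degrees, angles or conductances. The function $\phi$ need not be differentiable, and its Monge--Amp\`ere measure may be singular.

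The construction makes sense in $\R^d$. In every dimension we obtain convergence of the resolvents in $L^2$ and of the stationary walks, again with no ellipticity (Theorems \ref{t5.1} and \ref{t5.2}). For $d\ge3$, our proof of convergence from every starting point needs a geometric condition. It holds, for example, when the Monge--Amp\`ere density of the limit lies between positive constants (Theorem \ref{t6.1}).

The guiding idea comes from Caffarelli, Teymurazyan and Urbano \cite{CTU20}, who carried the theory of Caffarelli and Guti\'errez \cite{CG97} over to jump kernels that deform with a convex potential. One gives up Euclidean balls and works in the sections of the potential. An Aleksandrov--Bakelman--Pucci (ABP) estimate shows that a solution stays close to its envelope on a set of definite measure, and the geometry of sections turns this into pointwise information. Our kernels $c_{vw}$ deform in the same manner. However, the sections of a general $\phi$ do not have the engulfing property, so a set of definite measure is not enough. We need almost all of the measure.

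This is available because, for \eqref{1.1}, the ABP estimate is exact to first order. If $|Lf|\le1$, the Monge--Amp\`ere mass that the convex envelope of $\phi+sf$ gives to a vertex is at most
$$
\big(1+sLf+s^2\big)\,|\partial\phi|.
$$
The total mass does not depend on $s$, so this bound is almost an equality. We deduce that $f$ coincides with a difference of two convex functions, with Lipschitz constants of order $1/s$, outside a set of measure $O(s^2)$. The energy of the error is $O(s)$, whatever the potential. Thus smooth functions approximate solutions uniformly in $n$, and this identifies the limit. In the plane, every section of height $s$ has area much larger than $s^2$, which makes the approximation uniform.

Some ingredients are borrowed. Discrete ABP arguments based on subdifferential cells appear in \cite{H14,GP20}. Differentiating the envelope of a perturbed potential goes back to Aleksandrov and is central in \cite{BB10}. Linear equations are compared with auxiliary Monge--Amp\`ere equations, for other purposes, in \cite{GPS24}.

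Here is the plan. Section \ref{s2} introduces the tessellations, the sections and the limit operator. The ABP estimate is proved in Section \ref{s3} (Theorem \ref{t3.1}). In Section \ref{s4} we use it to build a smooth function that is close in energy to a given solution. This yields the $L^2$ convergence in Section \ref{s5}. In Section \ref{s6} we pass to uniform convergence and return to Tutte embeddings.

\section{Preparatory material}\label{s2}

It is convenient to work with the Legendre transform of the potential, for which the vertices become cells and the Monge--Amp\`ere measure becomes Lebesgue measure. Throughout, $d\ge2$, $Y\subset\R^d$ is a convex body and $R=\max_{p\in Y}|p|$. Bars denote volume or $(d-1)$-dimensional area, as appropriate.

\subsection{Tessellations}

Let $\Psi$ be a convex function with finitely many affine pieces on $Y$. Write
$$
\Psi=\max_{i\in I}\ell_i\quad\text{on }Y,\qquad \ell_i(p)=x_i\cdot p-b_i,
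$$
where the \emph{sites} $x_i$ are distinct and each \emph{cell} $P_i=\{p\in Y:\Psi(p)=\ell_i(p)\}$ has positive volume. Two cells are neighbours if $\Sigma_{ij}=P_i\cap P_j$ has positive area. The outer normal of $P_i$ on $\Sigma_{ij}$ is then $\nu_{ij}=(x_j-x_i)/|x_j-x_i|$. Set
$$
a_{ij}=\frac{|\Sigma_{ij}|}{|x_i-x_j|},\qquad Lu_i=\frac1{|P_i|}\sum_j a_{ij}(u_j-u_i).
$$
These weights are familiar from semi-discrete optimal transport \cite{KMT19}.

We identify a function on $I$ with a piecewise constant function on $Y$, and integrals with no indicated domain are over $Y$. A function $F$ on $\R^d$ is identified with $i\mapsto F(x_i)$. Summing over unordered pairs,
$$
E(u,v):=\sum a_{ij}(u_i-u_j)(v_i-v_j)=-\int v\,Lu .
$$
We write $E(u)=E(u,u)$, and note that $\int Lu=0$.

The height of $\Psi$ above its supporting planes is
$$
D_i(p)=\Psi(p)-\ell_i(p)\ge0,\qquad p\in Y.
$$
For $y\in\Sigma_{ij}$ we have
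\begin{equation}\label{2.1}
D_j(p)-D_i(p)=(x_j-x_i)\cdot(y-p).
\end{equation}
Since $(y-p)\cdot\nu\ge0$ on $\partial Y$, the divergence theorem shows that the function $i\mapsto D_i(p)$ satisfies
\begin{equation}\label{2.2}
LD(p)_i=\frac1{|P_i|}\int_{\partial P_i\setminus\partial Y}(y-p)\cdot\nu\le d .
\end{equation}
If $P_i\subset\inte Y$, equality holds in \eqref{2.2}, and the coordinates of $x$ are harmonic at $i$.

In $\inte Y$, the Hessian of $\Psi$ is the measure
\begin{equation}\label{2.3}
D^2\Psi=\sum|x_i-x_j|\,\nu_{ij}\otimes\nu_{ij}\,\mathcal H^{d-1}|_{\Sigma_{ij}}.
\end{equation}
Hence, for every open convex $S\subset Y$ and every $x\in\R^d$,
\begin{equation}\label{2.4}
\sum|x_i-x_j|\,|\Sigma_{ij}\cap S|=\int_{\partial S}(\nabla\Psi-x)\cdot\nu\le|\partial S|\sup_S|\nabla\Psi-x|.
\end{equation}

\subsection{Sections of the limit}

Our standing assumption on a sequence of tessellations of $Y$ is the following.

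\medskip
\noindent\textbf{(H)} \emph{The convex functions $\Psi_n$ converge pointwise, on an open convex neighbourhood of $Y$, to a differentiable function $\Phi$.}
\medskip

Differentiability of $\Phi$ is the dual form of strict convexity of $\phi$. We usually omit the index $n$ from cells and sites. By \cite[Theorems 24.5 and 25.5]{R70}, $\nabla\Phi$ is continuous and
$$
\varepsilon_n:=\max_i\max_{y\in P_i}|x_i-\nabla\Phi(y)|\longrightarrow0 .
$$
In particular, neighbouring sites are at distance at most $2\varepsilon_n$. For $y,p\in Y$, put
$$
\rho(y,p)=\Phi(p)-\Phi(y)-\nabla\Phi(y)\cdot(p-y),\qquad S_r(y)=\{p\in Y:\rho(y,p)<r\}.
$$
The convex sets $S_r(y)$ are the \emph{sections}. As $\Psi_n-\Phi$ is $\varepsilon_n$-Lipschitz on $Y$,
\begin{equation}\label{2.5}
|D_i(p)-\rho(y,p)|\le4R\varepsilon_n\qquad\text{for }y\in P_i,\ p\in Y.
\end{equation}
If $\rho(y,p)=0$, then $\nabla\Phi(p)=\nabla\Phi(y)$. By compactness, for each $\eta>0$ there is $c_\eta>0$ such that
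\begin{equation}\label{2.6}
|\nabla\Phi(y)-\nabla\Phi(p)|\ge\eta\quad\Longrightarrow\quad\rho(y,p)\ge c_\eta .
\end{equation}
Convexity also gives $|S_{\kappa r}(y)|\le\kappa^d|S_r(y)|$ for $\kappa\ge1$.

In Section \ref{s6} we use one of two further properties.

\medskip
\noindent\textbf{(V)} \emph{Volume: $r^{-2}\inf_{y\in Y}|S_r(y)|\to\infty$ as $r\to0$.}

\smallskip
\noindent\textbf{(E)} \emph{Engulfing: there is $\theta\ge1$ such that $p\in S_r(y)$ implies $S_r(y)\subset S_{\theta r}(p)$.}
\medskip

Property (E) holds when $\det D^2\Phi$ lies between positive constants in $\R^d$, which is the setting of \cite{CTU20}; see \cite{CG97,G16}. Property (V) is automatic in the plane.

\begin{lemma}\label{l2.1}
If $d=2$, then \emph{(H)} implies \emph{(V)}.
\end{lemma}

\begin{proof}
We have $\rho(y,p)=o(|p-y|)$ uniformly on $Y$. Given $M>0$, it follows that $S_r(y)\supset Y\cap B_{Mr}(y)$ for all small $r$. The latter set has area at least $c(Y)M^2r^2$.
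\end{proof}

\subsection{The limit operator}

Let $\X=\nabla\Phi(Y)$, and let $\mu$ be the image under $\nabla\Phi$ of Lebesgue measure on $Y$. The support of $\mu$ is the compact set $\X$. For smooth $F$ on $\R^d$, define
$$
\E(F)=\int_{\inte Y}\nabla F(\nabla\Phi)\cdot D^2\Phi\,\nabla F(\nabla\Phi),
$$
where $D^2\Phi$ is a nonnegative matrix-valued measure.

\begin{lemma}\label{l2.2}
The form $\E$ is closable in $L^2(\mu)$. Moreover, $E_n(F)\to\E(F)$, uniformly for $F$ in bounded subsets of $C^2(\R^d)$.
\end{lemma}

\begin{proof}
Suppose that $F_k\to0$ in $L^2(\mu)$ and that $\xi_k=\nabla F_k(\nabla\Phi)$ converges to $\xi$ in $L^2(D^2\Phi)$. The map $\nabla\Phi$ is continuous and of bounded variation. The chain rule \cite[Theorem 3.96]{AFP00} therefore gives, for $J\in C_c^\infty(\inte Y;\R^d)$,
$$
\int J\cdot D^2\Phi\,\xi_k=-\int F_k(\nabla\Phi)\operatorname{div}J\longrightarrow0 .
$$
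Such fields $J$ are dense in $L^2(D^2\Phi)$, so $\xi=0$. This proves closability.

For $y\in\Sigma_{ij}$,
$$
F(x_j)-F(x_i)=|x_j-x_i|\big(\nabla F(\nabla\Phi(y))\cdot\nu_{ij}+O(\varepsilon_n)\big).
$$
By \eqref{2.3} and \eqref{2.4}, $E_n(F)$ differs by $O(\varepsilon_n)$ from the expression defining $\E(F)$ with $D^2\Psi_n$ in place of $D^2\Phi$. These measures converge to $D^2\Phi$ in distributions. No mass escapes to $\partial Y$, because
$$
\Delta\Psi_n(\inte Y)=\int_{\partial Y}\nabla\Psi_n\cdot\nu\longrightarrow\int_{\partial Y}\nabla\Phi\cdot\nu=\Delta\Phi(\inte Y).
$$
Hence $E_n(F)\to\E(F)$. Uniformity follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The closure of $\E$ is a Dirichlet form. We denote its generator by $\mathcal L$ and its resolvent by $G_\alpha=(\alpha-\mathcal L)^{-1}$. When $\Phi$ is smooth with positive definite Hessian, $\mathcal L$ is the operator \eqref{1.2} for $\phi=\Phi^*$, with conormal reflection on $\partial\X$.

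\section{The ABP estimate}\label{s3}

In this section and the next, the tessellation is fixed and arbitrary. For $u:I\to\R$, we slide the functions $-D(p)$ up against $u$, as one does with paraboloids, and record the slopes that touch at $i$:
$$
N_i(u)=\{p\in Y:\ u_i+D_i(p)\le u_k+D_k(p)\text{ for all }k\in I\}.
$$
These compact convex sets are the cells of $\max_k(\ell_k-u_k)$. Thus $N_i(0)=P_i$ and
\begin{equation}\label{3.1}
\sum_i|N_i(u)|=|Y|.
\end{equation}

\begin{lemma}\label{l3.1}
If $N_i(u)\ne\emptyset$, then
$$
\left(\frac{|N_i(u)|}{|P_i|}\right)^{1/d}\le1+\frac{Lu_i}{d}.
$$
\end{lemma}

\begin{proof}
Let $h$ be the support function of $N_i(u)$. By \eqref{2.1},
$$
h(\nu_{ij})\le y\cdot\nu_{ij}+\frac{u_j-u_i}{|x_j-x_i|}\qquad\text{for }y\in\Sigma_{ij}.
$$
At $y\in\partial P_i\cap\partial Y$ we have $h(\nu)\le y\cdot\nu$, since $N_i(u)\subset Y$. Minkowski's first inequality \cite[Theorem 7.2.1]{S14} now gives
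$$
d\,|P_i|^{1-1/d}|N_i(u)|^{1/d}\le\int_{\partial P_i}h(\nu)\le d\,|P_i|+|P_i|\,Lu_i. \qedhere
$$
\end{proof}

Call a convex function on $\R^d$ \emph{admissible} if it has a subgradient in $Y$ at every point. Such a function is $R$-Lipschitz. If $\psi$ is admissible and $u_i=\psi(x_i)-b_i$, then $u_k+D_k(p)=\psi(x_k)-p\cdot x_k+\Psi(p)$. Therefore
\begin{equation}\label{3.2}
\emptyset\ne Y\cap\partial\psi(x_i)\subset N_i(u)\qquad\text{for every }i.
\end{equation}
The \emph{envelope} of an arbitrary $u:I\to\R$ is the admissible function
$$
\Gamma_u(x)=\max_{p\in Y}\min_k\{b_k+u_k+p\cdot(x-x_k)\}.
$$
It satisfies $\Gamma_u(x_i)\le b_i+u_i$. If $p\in N_i(u)$, the minimum above is attained at $k=i$, so
\begin{equation}\label{3.3}
\Gamma_u(x_i)=b_i+u_i\qquad\text{and}\qquad p\in\partial\Gamma_u(x_i).
\end{equation}
In particular, $\Gamma_0(x_i)=b_i$ for all $i$.

The next theorem is the main estimate of the paper. Its constants do not depend on the tessellation.

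\begin{theorem}\label{t3.1}
Let $|Lf|\le1$ and $0<s\le1$, and put
$$
g=\frac{\Gamma_{sf}-\Gamma_0}{s}.
$$
Then $g$ is $(2R/s)$-Lipschitz, takes values in $[\min f,\max f]$, and satisfies $g(x_k)\le f_k$ for all $k$. There is a set $Z\subset Y$ with $|Y\setminus Z|\le9s^2|Y|$ such that
\begin{equation}\label{3.4}
f_k-g(x_k)\le\frac2s\,D_k(p)\qquad\text{for all }k\in I,\ p\in Z.
\end{equation}
Moreover,
\begin{equation}\label{3.5}
\int|L(f-g)|\le12\,d\,s\,|Y|.
\end{equation}
\end{theorem}

\begin{proof}
The first assertions follow from the definition of the envelope. Set
$$
A_i^\pm=\Big(1\pm\frac sdLf_i\Big)^d,\qquad\text{so that}\qquad\frac14\le A^\pm\le1\pm sLf+s^2 .
$$
By Lemma \ref{l3.1}, we can write
$$
|N_i(\pm sf)|=(1-\delta_i^\pm)A_i^\pm|P_i|,\qquad 0\le\delta_i^\pm\le1 .
$$
Using \eqref{3.1} and $\int Lf=0$, we get $\int\delta^\pm A^\pm=\int(A^\pm-1)\le s^2|Y|$. Hence
\begin{equation}\label{3.6}
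\int\delta^\pm\le4s^2|Y|.
\end{equation}

Let $Z$ be the union of the sets
$$
Z_i=\tfrac12\big(N_i(sf)+N_i(-sf)\big).
$$
Take $p=\frac12(p_++p_-)$ with $p_\pm\in N_i(\pm sf)$. The functions $D_i-D_k$ are affine, so adding the inequalities that define $p_\pm$ gives $D_i(p)\le D_k(p)$ for all $k$. Thus $Z_i\subset P_i$. Since $\sqrt{A^+A^-}\ge1-s^2$, the Brunn--Minkowski inequality yields
$$
|Z_i|\ge\sqrt{|N_i(sf)|\,|N_i(-sf)|}\ge(1-s^2-\delta_i^+-\delta_i^-)\,|P_i|.
$$
Summing and using \eqref{3.6}, we obtain $|Y\setminus Z|\le9s^2|Y|$.

With $p$ and $p_\pm$ as above, \eqref{3.3} gives
$$
\Gamma_{\pm sf}(x_k)\ge b_i\pm sf_i+p_\pm\cdot(x_k-x_i).
$$
We add these two inequalities and use $\ell_i(p)=\Psi(p)$ to get
$$
\Gamma_{sf}(x_k)+\Gamma_{-sf}(x_k)\ge2b_k-2D_k(p).
$$
Since $\Gamma_{-sf}(x_k)\le b_k-sf_k$, this implies \eqref{3.4}.

Finally, $sg(x_i)=\Gamma_{sf}(x_i)-b_i$. By \eqref{3.2} and \eqref{3.3}, the set $N_i(sg)$ is nonempty and contains $N_i(sf)$. Lemma \ref{l3.1}, applied to $sg$, shows that
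$$
1+\frac sdLg_i\ge(1-\delta_i^+)^{1/d}\Big(1+\frac sdLf_i\Big)\ge1+\frac sdLf_i-\frac32\delta_i^+ .
$$
So $L(f-g)\le\frac{3d}{2s}\delta^+$. As $L(f-g)$ has integral zero, \eqref{3.5} follows from \eqref{3.6}.
\end{proof}

\section{An auxiliary function}\label{s4}

Lemma \ref{l2.2} lets us pass to the limit only in the energy of smooth functions. For a degenerate form, the discrete solutions could in principle achieve a lower energy than any smooth competitor. The function constructed here rules this out.

\begin{lemma}\label{l4.1}
If $\psi$ and $\psi'$ are admissible, then $\int|L(\psi-\psi')|\le4d|Y|$.
\end{lemma}

\begin{proof}
By \eqref{3.2} and Lemma \ref{l3.1}, $L(\psi-\Gamma_0)\ge-d$. This function has integral zero, so its $L^1$ norm is at most $2d|Y|$. The same holds for $\psi'$.
\end{proof}

\begin{theorem}\label{t4.1}
Let $|Lf|\le1$, $|f|\le M$ and $0<s\le1$. There is $F\in C^\infty(\R^d)$ such that
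$$
\|F\|_{C^2(\R^d)}\le Cs^{-4}\qquad\text{and}\qquad E(f-F)+\int(f-F)^2\le Cs,
$$
where $C$ depends only on $d$, $Y$ and $M$.
\end{theorem}

\begin{proof}
Let $g$ and $Z$ be as in Theorem \ref{t3.1}. We have $0\le f-g\le2M$, and \eqref{3.4} shows that $f=g$ on every cell that meets $Z$. Together with \eqref{3.5}, this gives
$$
\int(f-g)^2\le Cs^2,\qquad E(f-g)\le2M\int|L(f-g)|\le Cs .
$$
Let $F=g*\zeta$, where $\zeta$ is a standard mollifier of radius $s^3$. The Lipschitz bound on $g$ gives the bound on $\|F\|_{C^2}$, and also $|F-g|\le2Rs^2$. Mollification preserves admissibility, because $Y$ is convex. Hence both $sF$ and $sg$ are differences of admissible functions. By Lemma \ref{l4.1},
$$
E(F-g)\le2Rs^2\int|L(F-g)|\le16\,dR\,|Y|\,s .
$$
The triangle inequality completes the proof.
\end{proof}

\section{Towards the invariance principle}\label{s5}

We now assume (H), and nothing else. For $h\in L^2(\mu)$, let $\pi_nh$ be the function whose value on each cell is the average of $h\circ\nabla\Phi$ over that cell. Then $\pi_nh\to h\circ\nabla\Phi$ uniformly if $h\in C(\X)$, and hence in $L^2(Y)$ for all $h\in L^2(\mu)$.

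\begin{theorem}\label{t5.1}
Let $\alpha>0$, $h\in C(\X)$ and $f_n=(\alpha-L_n)^{-1}\pi_nh$. Then
$$
f_n\longrightarrow(G_\alpha h)\circ\nabla\Phi\qquad\text{in }L^2(Y).
$$
\end{theorem}

\begin{proof}
We may assume that $|h|\le\frac12$. The maximum principle gives $|\alpha f_n|\le\frac12$, so $|L_nf_n|\le1$. Put
\begin{align*}
J_n(u)&=E_n(u)+\int(\alpha u^2-2u\,\pi_nh),\\
J(F)&=\E(F)+\int_\X(\alpha F^2-2Fh)\,d\mu ,
\end{align*}
and let $m$ be the infimum of $J$ over smooth functions. For every $u$,
\begin{equation}\label{5.1}
J_n(u)-J_n(f_n)=E_n(u-f_n)+\alpha\int(u-f_n)^2 .
\end{equation}
In the same way, $\alpha\|F-G_\alpha h\|^2_{L^2(\mu)}\le J(F)-m$ for smooth $F$.

By Lemma \ref{l2.2}, $J_n\to J$ uniformly on bounded subsets of $C^2$. Fix $s$, and let $F_n$ be the function that Theorem \ref{t4.1} associates with $f_n$. The $F_n$ are bounded in $C^2$, so \eqref{5.1} gives
$$
J_n(f_n)\ge J_n(F_n)-Cs\ge m-Cs-o(1).
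$$
Letting $s\to0$, we find that $\liminf J_n(f_n)\ge m$.

Now take a smooth $F$ with $J(F)\le m+\eta$. By \eqref{5.1} again,
$$
\limsup_{n\to\infty}\ \alpha\int(F-f_n)^2\le\eta .
$$
Also, $F(\nabla\Psi_n)\to F(\nabla\Phi)$ uniformly and $\alpha\|F-G_\alpha h\|^2_{L^2(\mu)}\le\eta$. Since $\eta>0$ is arbitrary, the result follows.
\end{proof}

Let $i_t$ be the continuous time Markov chain with generator $L_n$, and let $X^n_t=x_{i_t}$. Convergence in law refers to the Skorokhod topology. Our limits are continuous, so this amounts to locally uniform convergence of paths.

\begin{lemma}\label{l5.1}
For each $\eta>0$ there is $C_\eta$ such that, for all large $n$, all $T>0$ and every starting cell,
\begin{equation}\label{5.2}
\mathbb P\Big(\sup_{t\le T}|X^n_t-X^n_0|\ge\eta\Big)\le C_\eta T .
\end{equation}
The processes $X^n$ are tight for any initial distributions, and their limit points are continuous.
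\end{lemma}

\begin{proof}
Take $y$ in the starting cell. By \eqref{2.2}, $D_{i_t}(y)-d\,t$ is a supermartingale that starts at zero. By \eqref{2.5} and \eqref{2.6}, for large $n$ we have $D_{i_t}(y)\ge\frac12c_{\eta/2}$ whenever $|X^n_t-X^n_0|\ge\eta$. Optional stopping gives \eqref{5.2}. The strong Markov property and Aldous' criterion \cite[Theorem VI.4.5]{JS03} then give tightness. The jumps have size at most $2\varepsilon_n$.
\end{proof}

We will use the Trotter--Kurtz theorem \cite[Theorem 1.6.1]{EK86} in the following form. Write $f_n\to f$ when $\|f_n-\pi_nf\|\to0$. Suppose that for each $f$ in a core of $\mathcal L$ there are $f_n\to f$ with $L_nf_n\to\mathcal Lf$. Then $e^{tL_n}\pi_nf\to e^{t\mathcal L}f$ for all $f$ and all $t\ge0$.

\begin{theorem}\label{t5.2}
Let the walks start from their invariant distributions $|P_i|/|Y|$. Then $X^n$ converges in law to the continuous Markov process with semigroup $e^{t\mathcal L}$ and initial distribution $\mu/|Y|$.
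\end{theorem}

\begin{proof}
The functions $f=G_1h$ with $h\in C(\X)$ form a core in $L^2(\mu)$. By Theorem \ref{t5.1}, $f_n=(1-L_n)^{-1}\pi_nh\to f$, and $L_nf_n=f_n-\pi_nh\to\mathcal Lf$. Hence the semigroups converge in $L^2$. The finite-dimensional distributions are obtained by alternately applying the semigroup and multiplying by continuous functions, so they converge too. Lemma \ref{l5.1} provides tightness.
\end{proof}

\section{The invariance principle and consequences}\label{s6}

To start the walk from a given point, we need the convergence in Theorem \ref{t5.1} to be uniform. This is where the geometry of the sections enters. In the next two lemmas we keep the notation of that theorem, with $|h|\le\frac12$. We prove that $G_\alpha h$ has a continuous version $f$ on $\X$, and that
\begin{equation}\label{6.1}
\max_i|f_n(i)-\pi_nf(i)|\longrightarrow0 .
\end{equation}

\begin{lemma}\label{l6.1}
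Under \emph{(H)} and \emph{(V)}, the convergence \eqref{6.1} holds.
\end{lemma}

\begin{proof}
Given $\eta>0$, use (V) to choose $s$ with $|S_{\eta s}(y)|>9s^2|Y|$ for all $y\in Y$. Apply Theorem \ref{t3.1} to $f_n$, obtaining $g_n$ and $Z$. For every $k$ and $y\in P_k$, the section $S_{\eta s}(y)$ contains a point of $Z$. By \eqref{3.4} and \eqref{2.5},
$$
0\le f_n(k)-g_n(x_k)\le2\eta+\frac{8R\varepsilon_n}{s}.
$$
For fixed $\eta$, the functions $g_n$ are uniformly bounded and uniformly Lipschitz. By the Arzel\`a--Ascoli theorem and a diagonal argument, every subsequence has a further subsequence along which \eqref{6.1} holds for some $f\in C(\X)$. Theorem \ref{t5.1} shows that $f=G_\alpha h$ almost everywhere. This determines $f$, because $\mu$ has full support.
\end{proof}

Under (E), we combine Lemma \ref{l3.1} with the normalization of sections, as in \cite{CG97,CTU20}, and with Moser's logarithmic estimate \cite{M61}.

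\begin{lemma}\label{l6.2}
Under \emph{(H)} and \emph{(E)}, the convergence \eqref{6.1} holds.
\end{lemma}

\begin{proof}
Fix $x=\nabla\Phi(y)\in\X$. Let $m_-$ and $m_+$ be the lower and upper limits of $f_n(k)$ as $n\to\infty$ and $x_k\to x$. It suffices to prove that $m_-=m_+$ for every $x$. The common value is then continuous and satisfies \eqref{6.1}, and Theorem \ref{t5.1} identifies it. Below, $C$ and $c$ depend only on $d$ and $\theta$.

Let $\eta>0$ be small, let $0<r\le\eta$, and set
$$
S=S_{6\theta^2r}(y),\qquad S'=S_{15\theta^4r}(y),\qquad u=f_n-m_-+2\eta .
$$
The volumes of $S_r(y)$, $S$ and $S'$ are comparable. By \eqref{2.6}, if $r$ is small enough and $n$ is large, then $u\ge\eta$ on all cells that meet $S'$. Along a subsequence, there are cells $k_n$ with $x_{k_n}\to x$ and $u_{k_n}\le3\eta$. For $y_n\in P_{k_n}$ we have
$$
0\le\rho(y,y_n)\le(\nabla\Phi(y_n)-x)\cdot(y_n-y)\longrightarrow0 .
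$$
So these cells meet $S'$, and $D_{k_n}\to\rho(y,\cdot)$ uniformly on $Y$. We work along this subsequence, with $n$ large.

\smallskip
\noindent\emph{The contact set.} Let $v=\min(ru/\eta,5r)$ on the cells that meet $S'$, and $v=5r$ on the others. If $p\in S_r(y)$ and $p\in N_i(v)$, then
$$
v_i+D_i(p)\le v_{k_n}+D_{k_n}(p)<5r .
$$
Hence $u_i<5\eta$, and $\rho(z,p)<6r$ for all $z\in P_i$. Two applications of (E) give $P_i\subset S$. All neighbours of $P_i$ thus meet $S'$, so $Lv_i\le(r/\eta)Lu_i\le1$. By Lemma \ref{l3.1}, $|N_i(v)|\le3|P_i|$. The sets $N_i(v)$ in question cover $S_r(y)$, and therefore
\begin{equation}\label{6.2}
|\{u<5\eta\}\cap S|\ge c|S| .
\end{equation}

\noindent\emph{The logarithm.} Put $T=7\theta^3r$. By (E) and \eqref{2.5}, $D_i\le T$ on $S$ for every cell that meets $S$. Let $\widetilde\chi_i=(2-D_i(y)/T)^+$ and $\chi=\min(1,\widetilde\chi)$. Then $\chi=1$ on those cells, and by (E) $\chi$ vanishes on every cell not contained in $S'$. From \eqref{2.2},
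$$
E(\chi)\le E(\widetilde\chi)=-\int\widetilde\chi\,L\widetilde\chi\le\frac{2d}{T}|S'| .
$$
Summing over the edges with an endpoint in the support of $\chi$, we have
$$
\sum a_{ij}u_iu_j\Big(\frac{\chi_i}{u_i}-\frac{\chi_j}{u_j}\Big)^2=E(\chi)+\int\frac{\chi^2}{u}Lu\le\frac{C|S|}{r}.
$$
Since $(\log a-\log b)^2\le(a-b)^2/(ab)$ for $a,b>0$, the function $w=\log u$ satisfies
\begin{equation}\label{6.3}
\frac r{|S|}\sum\frac{|\Sigma_{ij}\cap S|}{|x_i-x_j|}(w_i-w_j)^2\le C .
\end{equation}

An affine change $p\mapsto Ap+b$, with the sites transformed by $A^{-T}$, multiplies both $|S|$ and the weights in \eqref{6.3} by $|\det A|$. By John's lemma, we may thus assume that $S$ lies between concentric balls of radii $1$ and $d$. If $P_i$ meets $S$, the functions $D_i$, $\rho(y,\cdot)$ and $\Psi_n-\Phi$ all have oscillation at most $Cr$ on $S$. So does $p\mapsto(x_i-x)\cdot p$, and hence $|x_i-x|\le Cr$. Let $w_S$ be the average of $w$ on $S$. The Poincar\'e inequality in $BV$, the Cauchy--Schwarz inequality, \eqref{2.4} and \eqref{6.3} give
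\begin{equation}\label{6.4}
\frac1{|S|}\int_S|w-w_S|\le C\sum|\Sigma_{ij}\cap S|\,|w_i-w_j|\le C .
\end{equation}
The left-hand side is affine invariant, so the bound holds in the original coordinates.

\smallskip
By \eqref{6.2} and \eqref{6.4}, $w_S\le\log\eta+C$. If $\eta$ is small, \eqref{6.4} then shows that $u\le\sqrt\eta$ on three quarters of $S$. Theorem \ref{t5.1} allows us to pass to the limit. We get $(G_\alpha h)\circ\nabla\Phi\le m_-+2\sqrt\eta$ on more than half of $S$, for all small $r$. Applied to $-f_n$, the same argument gives $(G_\alpha h)\circ\nabla\Phi\ge m_+-2\sqrt\eta$ on more than half of $S$. Thus $m_+-m_-\le4\sqrt\eta$.
\end{proof}

\begin{theorem}\label{t6.1}
Assume \emph{(H)}. If $d\ge3$, assume also \emph{(V)} or \emph{(E)}. Then $e^{t\mathcal L}$ is the semigroup of a continuous Feller process $X$ on $\X$. If the starting sites converge to $x\in\X$, then $X^n$ converges in law to $X$ started at $x$.
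\end{theorem}

\begin{proof}
By Lemmas \ref{l2.1}, \ref{l6.1} and \ref{l6.2}, the operators $\alpha G_\alpha$ are positive contractions of $C(\X)$ that preserve constants, and they satisfy the resolvent identity. Applying \eqref{5.2} at an independent exponential time and using \eqref{6.1}, we see that $\alpha G_\alpha h\to h$ uniformly as $\alpha\to\infty$. By the Hille--Yosida theorem, $G_\alpha$ is the resolvent of a Feller semigroup. We now repeat the proof of Theorem \ref{t5.2} in the supremum norm, with \eqref{6.1} in place of Theorem \ref{t5.1}.
\end{proof}

We can now treat Tutte embeddings. A bounded convex domain is called strictly convex if each supporting line meets its closure in a single point.

\begin{theorem}\label{t6.2}
Let $U\subset\R^2$ be open and convex. Consider Tutte embeddings that cover $U$ and whose potentials $\phi_n$ converge pointwise on $U$ to a strictly convex function $\phi$. Let $\Omega\Subset U$ be a strictly convex domain.
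\begin{itemize}
\item[(i)] Let $M^n$ be the walk with generator \eqref{1.1}, started at a vertex $v_n$ and stopped on leaving $\Omega$. If $v_n\to x\in\overline\Omega$, then $M^n$ converges in law to a continuous martingale $M$, whose law depends only on $\phi$, $\Omega$ and $x$.
\item[(ii)] If the walks are parametrized instead so that $|M^n_t|^2-t$ is a martingale up to the exit time, they converge to $M$ parametrized in the same way.
\item[(iii)] Let $\beta\in C(U)$. Let $H_n$ be discrete harmonic at the vertices in $\Omega$ and equal to $\beta$ at the other vertices. Then $H_n$ converges uniformly on $\overline\Omega$ to the continuous function $H(x)=\mathbb E_x\beta(M_\infty)$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose a closed convex polygon $K\subset U$ with $\overline\Omega\subset\inte K$, and a closed disc $Y$ with $\partial\phi(K)\subset\inte Y$. For large $n$, also $\partial\phi_n(K)\subset\inte Y$. Define, on $\R^2$,
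$$
\Psi_n(p)=\max_{z\in K}\{p\cdot z-\phi_n(z)\},\qquad\Phi(p)=\max_{z\in K}\{p\cdot z-\phi(z)\}.
$$
The second maximum is attained at a single point, so $\Phi$ is differentiable. Thus (H) holds, and $K\subset\X$.

A vertex $v\in\inte K$ is a site, and its cell is the polygon $\partial\phi_n(v)$. The side of this cell dual to an edge $vw$ has length $c_{vw}|v-w|$. It is shared with the cell of $w$, or with the cell of the point where the edge leaves $K$. Neighbouring sites are within $2\varepsilon_n$ of each other, so the second case does not occur when $v$ lies in a fixed compact subset of $\inte K$ and $n$ is large. On such a set, $L_n$ is the operator \eqref{1.1}. Theorem \ref{t6.1} gives $X^n\to X$ in law, and $X$ depends only on $\phi$, $K$ and $Y$.

\smallskip
(i) Let $\Omega_\delta$ be the open $\delta$-neighbourhood of $\Omega$, with $\delta$ small. Up to the exit time from $\Omega_\delta$, both $X^n_t$ and $D_{i_t}(p)-2t$ are martingales, by \eqref{2.2}. Hence the expected exit times are bounded uniformly in $n$. The exit time is monotone in $\delta$. So, for all but countably many $\delta$, it is almost surely a continuous functional at the path $X$. For these $\delta$, the walks stopped on leaving $\Omega_\delta$ converge in law, uniformly on $[0,\infty)$. As $\delta\to0$, their limits converge to $X$ stopped on leaving $\overline\Omega$. Call this process $M$.

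It remains to show that the walk moves little between its exits from $\Omega$ and from $\Omega_\delta$. At the first of these times, it is within $o(1)$ of a point $z\in\partial\Omega$. Let $\ell$ be an affine function with $|\nabla\ell|=1$, $\ell(z)=0$ and $\ell\ge0$ on $\Omega$. Fix $\eta>0$. By strict convexity and compactness, there is $c>0$, independent of $z$ and $\ell$, such that $\ell\ge c$ on $\Omega_{2\delta}\setminus B_\eta(z)$ for all small $\delta$. Between the two exits, $\ell(X^n)+2\delta$ is a nonnegative martingale whose initial value is at most $3\delta$. The probability that the walk leaves $B_\eta(z)$ during this time is therefore at most $3\delta/c$. Letting $n\to\infty$ and then $\delta\to0$ proves (i), with uniform convergence on $[0,\infty)$.

\smallskip
(ii) Let $Q^n$ and $Q$ be the traces of the predictable quadratic variations of $M^n$ and $M$. The new walk is $M^n\circ(Q^n)^{-1}$. The martingales $M^n$ are bounded and their jumps are at most $2\varepsilon_n$. Hence they converge jointly with their quadratic variations \cite[Section VI.6]{JS03}, whose traces differ from $Q^n$ by $O(\varepsilon_n)$ in $L^2$. By Skorokhod's representation, we may assume that $(M^n,Q^n)\to(M,Q)$ uniformly, almost surely. A continuous martingale is constant wherever its quadratic variation is, so $M=W\circ Q$ with $W$ continuous. It follows that $M^n-W\circ Q^n\to0$ uniformly. Since $Q^n$ is continuous, this proves (ii).

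\smallskip
(iii) We have $H_n(v_n)=\mathbb E\beta(M^n_\infty)$. By (i), this tends to $H(x)$ whenever $v_n\to x\in\overline\Omega$. Every point of $\overline\Omega$ is a limit of vertices, so $H$ is continuous and the convergence is uniform.
\end{proof}

\begin{remark}\label{r6.1}
Some hypothesis on $\phi$ is necessary. Take rectangular lattices of vanishing mesh, with constant horizontal and vertical conductances, and multiply all conductances by $1/n$. The potentials tend to zero, while the limit equation depends on the ratio of the two conductances.
\end{remark}

\begin{remark}\label{r6.2}
For $d\ge3$, we do not know whether \emph{(H)} alone gives convergence from every starting point. We also make no claim about harmonic conjugates or pointwise convergence of Green's functions, both of which are treated in \cite{BCLR25} under \eqref{1.3}.
\end{remark}

\end{document}
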